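\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\T}{\mathcal T}
\newcommand{\tO}{\widetilde O}

\title{Tight Distance Labels for Minor-Closed Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every proper minor-closed class has distance labels of $n^{1/3}(\log n)^{O(1)}$ bits: the exact distance between two vertices of an unweighted $n$-vertex graph of the class can be computed from their two labels. The best published bounds were $O(\sqrt n\log n)$ for these classes and $O(\sqrt n)$ for planar graphs. For every class that contains all planar graphs, our bound matches the $\Omega(n^{1/3})$ lower bound of Gavoille, Peleg, P\'erennes and Raz (J.~Algorithms 2004) up to a polylogarithmic factor. This determines the exponent of distance labeling for every minor-closed class: it is $0$, $1/3$ or $1$. For weighted graphs we obtain, again up to polylogarithmic factors, $\sqrt\Delta$ bits for all distances up to $\Delta$, and $\varepsilon^{-1/2}$ bits for $(1+\varepsilon)$-approximate distances, down from $\varepsilon^{-1}$. The results come from \emph{fans}, families of functions whose differences are unimodal. The minimum of a sum of members of two fans on $D$ points can be read from lists of about $\sqrt D$ numbers, and the distances to a shortest path are described by polylogarithmically many fans, even in the presence of vortices.
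\end{abstract}

\section{Introduction}

A \emph{distance labeling scheme} for a class of graphs gives each vertex of a graph in the class a binary string, so that a decoder that sees only the strings of $u$ and $v$ can output the distance between them. Its \emph{size} is the length of the longest string used on graphs with $n$ vertices. Adjacency labeling~\cite{KNR92} asks only whether this distance is $1$, and for minor-closed classes it is now understood up to lower-order terms. For distances, the published bounds leave even the exponent of $n$ undetermined.

\subsection{Previous Work}

Adjacency labels of size $(1+o(1))\log n$ were found for planar graphs by Dujmovi\'c et al.~\cite{DEGJMM21}, and for all proper minor-closed classes by Dujmovi\'c et al.~\cite{DGJMMW26}. Rotbart~\cite{Rot26} reduced the two lower-order terms to $O(\log\log n)$ and $O(\sqrt{\log n\log\log n})$.

Gavoille, Peleg, P\'erennes and Raz~\cite{GPPR04} showed that distance labels have size $\Theta(n)$ for general graphs and $O(\log^2n)$ for graphs of bounded treewidth. For planar graphs they proved the bounds $\Omega(n^{1/3})$ and $O(\sqrt n\log n)$. Their upper bound stores the distances to a separator, and so it holds in every proper minor-closed class by~\cite{AST90}. Gawrychowski and Uzna\'nski~\cite{GU16} improved it to $O(\sqrt n)$ for planar graphs. With polynomially bounded edge lengths the answer is $\Theta(\sqrt n\log n)$~\cite{AD16}. Abboud, Gawrychowski, Mozes and Weimann~\cite{AGMW18} proved that the counting argument behind the lower bound cannot beat $n^{1/3}$ in unweighted planar graphs by more than a polylogarithmic factor. The closest result to ours is due to Rotbart and Weimann~\cite{RW26}, who gave labels of size $O(n^{1/3}\log^2n)$ to the vertices of a single face of a planar graph.

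For $(1+\varepsilon)$-approximate distances, labels of $O(\varepsilon^{-1}\log n)$ words were given by Thorup~\cite{Tho04} and Klein~\cite{Kle02} for planar graphs, and by Abraham and Gavoille~\cite{AG06} for proper minor-closed classes.

\subsection{Our Results}

All graphs are undirected. In the statements below, the exponents of the logarithms are absolute constants, and the other constants depend on the class.

\begin{theorem}\label{thm:main}
The unweighted $n$-vertex graphs of any proper minor-closed class have a distance labeling scheme of size $n^{1/3}(\log n)^{O(1)}$.
\end{theorem}

A minor-closed class that misses some planar graph has bounded treewidth~\cite{RS86}. The bounds of~\cite{GPPR04} therefore complete the picture.

\begin{corollary}\label{cor:three}
The optimal size of distance labels for a minor-closed class is $O(\log^2n)$ if the class misses a planar graph, and $\Theta(n)$ if it contains all graphs. In every other case, and in particular for planar graphs, it lies between $\Omega(n^{1/3})$ and $n^{1/3}(\log n)^{O(1)}$.
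\end{corollary}

Theorem~\ref{thm:main} is the case $W=1$ of part~(b) of the next theorem.

\begin{theorem}\label{thm:weighted}
The $n$-vertex graphs of any proper minor-closed class have the following labels.
\begin{enumerate}[label=(\alph*),itemsep=0pt,topsep=2pt]
\item For nonnegative integer edge lengths and $\Delta\ge1$, labels of size $\sqrt\Delta\,(\log n\Delta)^{O(1)}$ that give the distance whenever it is at most $\Delta$.
\item For edge lengths in $\{1,\dots,W\}$ with $W\le\sqrt n$, labels of size $(nW)^{1/3}(\log n)^{O(1)}$ that give all distances.
\item For edge lengths in $[1,W]$ and $0<\varepsilon\le1$, labels of size $\varepsilon^{-1/2}(\log(nW/\varepsilon))^{O(1)}$ that give all distances within a factor $1+\varepsilon$.
\end{enumerate}
\end{theorem}

All three bounds are tight up to the logarithmic factors, already for planar graphs (Appendix~\ref{app:lower}). The appendix also shows that product structure, on which the adjacency schemes above rest, cannot give Theorem~\ref{thm:main}: subgraphs of $H\boxtimes P$, where $H$ has treewidth $3$ and $P$ is a path, need distance labels of size $\Omega(\sqrt n)$. We have not optimized the logarithmic factors, and our proof does not cover directed graphs.

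\paragraph{Our methods.} Distances above $n^{2/3}$ are handled by a hitting set, a standard device (see~\cite{ADKP16}). For shorter ones we use shortest-path separators, as in~\cite{Tho04,AG06}. The task is then to compute $\min_x(a(x)+b(x))$, where $a$ and $b$ list the distances from two vertices to the $D$ points of a shortest path. Storing $a$ and $b$ costs $D$ numbers, and we use about $\sqrt D$.

If the path lies on a face, the Monge property makes the difference of any two such functions unimodal. Related properties underlie~\cite{AGMW18} and the bounds on the number of distance patterns in~\cite{LP19,FMW26}. In the spirit of geometric cuttings~\cite{CS89}, we cut each function into about $\sqrt D$ pieces, each of whose shapes is shared by many other functions (Lemma~\ref{lem:good}). The main point is that for a fixed $a$, only about $\sqrt D$ of these shapes can contain the minimum on the intervals that $a$ is responsible for (Lemma~\ref{lem:active}). So $a$ can store the answer for each of them.

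In a vortex, shortest paths can cross without meeting, and the Monge property fails. A shortest path may also enter and leave a vortex arbitrarily often. We show that, after a prefix whose length the source can store, all these visits are summarized by at most two (Lemmas~\ref{lem:two} and~\ref{lem:run}). Such paths are captured by polylogarithmically many planar networks (Lemma~\ref{lem:vortex}). Handles are removed by gluing copies of the cut-open surface, as in the algorithm of Kutz~\cite{Kut06}.

\section{Preliminaries}\label{sec:prelim}

Logarithms have base $2$, and $\tO$ hides a fixed power of $\log(n\Delta)$. Edges have nonnegative lengths, and $d_G$ is the distance in $G$. Auxiliary graphs may have loops and parallel edges. In each graph we break ties between shortest paths by adding tiny generic positive amounts to the lengths, and we call the chosen paths \emph{geodesics}. Their lengths are still measured with the original values. A subpath of a geodesic is a geodesic, and two geodesics that meet intersect in a single subpath.

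The \emph{dyadic tree} on $2^\Lambda$ consecutive integers has their set as its root, and the children of a node are its two halves. The \emph{blocks} of a node $I$ are the siblings of $I$ and of its ancestors. There are at most $\Lambda$ of them, and they partition the complement of $I$.

\paragraph{Graph structure.} A \emph{vortex} of width $k$ with \emph{ports} $p_1,\dots,p_m$ is a graph with a path-decomposition $(B_1,\dots,B_m)$ such that $p_t\in B_t$ and $|B_t|\le k$. A graph is \emph{$k$-almost-embeddable} if, after at most $k$ \emph{apex} vertices are deleted, it is the union of the following graphs.
\begin{itemize}[itemsep=0pt,topsep=2pt]
\item A graph $G_0$, drawn without crossings on a compact connected surface of Euler genus at most $k$ with at most $k$ boundary circles.
\item Pairwise disjoint vortices of width $k$, one for each boundary circle. The circle meets the drawing exactly in the ports of its vortex, in their order, and the vortex shares no other vertex with $G_0$.
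\end{itemize}
In a tree-decomposition, an \emph{adhesion set} is the intersection of two adjacent bags. The \emph{torso} of a bag is the graph it induces, with its adhesion sets turned into cliques. We use the graph minor structure theorem~\cite{RS03}, and the separator of Lipton and Tarjan~\cite{LT79} in the form given by Thorup~\cite{Tho04}.

\begin{proposition}\label{prop:gm}
For every proper minor-closed class there is a $k$ such that each $n$-vertex graph of the class has a tree-decomposition with at most $n$ bags, whose adhesion sets have size at most $k$ and whose torsos are $k$-almost-embeddable.
\end{proposition}

\begin{proposition}\label{prop:sep}
A planar graph with nonnegative vertex weights and a rooted spanning tree has three root paths whose removal leaves components of at most half the total weight.
\end{proposition}

We will make every vortex \emph{layered}. For this, replace each of its vertices by one copy for each bag that contains it, and join consecutive copies by edges of length $0$. Put each old edge into one bag that contains its ends, and let the copy of $p_t$ in $B_t$ be the port. Distances do not change. The sets $B_t$, now called \emph{layers}, are disjoint, and each edge of the vortex lies within a layer or joins consecutive layers. The vertices of $B_t$ have \emph{position} $t$. A \emph{vortex disc} is the union of a graph $G_0$ drawn in a closed disc and one layered vortex on its boundary. Other vertices of $G_0$ may lie on the boundary arc between $p_m$ and $p_1$.

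\paragraph{Tables.} Our labels are 2-hop labels~\cite{CHKZ03} whose hubs need not be vertices. An \emph{entry} is a pair $(\kappa,\alpha)$ of an abstract \emph{key} $\kappa$ and an \emph{offset} $\alpha\ge0$. For lists $L,L'$ of entries, let
\[
\delta(L,L')=\min\{\alpha+\alpha':(\kappa,\alpha)\in L\text{ and }(\kappa,\alpha')\in L'\text{ for some }\kappa\},
\]
where $\min\emptyset=\infty$. A \emph{table} gives each vertex $u$ of $G$ two lists $L^+(u)$ and $L^-(u)$. Its \emph{size} is the length of its longest list, and its estimate is $\delta(u,v)=\delta(L^+(u),L^-(v))$. It is \emph{sound} if $\delta\ge d_G$. It \emph{covers} $(u,v)$ if $\delta(u,v)<d_G(u,v)+3$ and, in the case of integer lengths, $\delta(u,v)=d_G(u,v)$. A \emph{$\Delta$-table} is a sound table that covers all pairs at distance at most $\Delta$, and has integer offsets if the lengths are integers.

We combine tables by concatenating lists, always with disjoint sets of keys. Three operations preserve soundness.
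\begin{itemize}[itemsep=0pt,topsep=2pt]
\item Making $z$ a \emph{hub} for a set of vertices puts $(z,d_G(u,z))$ into both lists of each $u$ in the set. This covers their pairs that have a shortest path through $z$.
\item Let $H$ have a sound table, and let $\phi:V(H)\to V(G)$ not increase distances. A vertex $u$ of $G$ \emph{inherits} from $y\in V(H)$ by copying the lists of $y$ and adding $d_G(u,\phi(y))$ to the offsets.
\item We may add \emph{long} edges, of length $\lceil2\Delta\rceil+6$, before building a $\Delta$-table. Indeed, entries with offset at least $\Delta+3$ can be discarded from any $\Delta$-table. Every finite estimate is then smaller than the length of a long edge, and so it is sound for the original graph.
\end{itemize}

\paragraph{Fans.} We call $0,\dots,D-1$ the \emph{sites}. A function $f$ on the sites \emph{alternates} if there are four sites $x_1,x_2,x_3,x_4$ in cyclic order with $\max\{f(x_1),f(x_3)\}<\min\{f(x_2),f(x_4)\}$. A \emph{fan} is a finite family of nonnegative functions on the sites, with repetitions allowed, such that every member $b$ satisfies $|b(x+1)-b(x)|\le1$ and no difference of two members alternates. The first lemma is the usual Monge argument.

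\begin{lemma}\label{lem:monge}
Let $H$ be drawn in a closed disc, with distinct vertices $s_0,\dots,s_{D-1}$ on the boundary in this order, and with $d_H(s_x,s_{x+1})\le1$. Then any finite family of functions $x\mapsto c+d_H(y,s_x)$, with $c\ge0$ and $y$ in the component of $s_0$, is a fan.
\end{lemma}
\begin{proof}
Suppose that $f(x)=d_H(y,s_x)-d_H(y',s_x)$ alternates on $x_1,\dots,x_4$. The geodesics from $y$ to $s_{x_1}$ and $s_{x_3}$ must meet those from $y'$ to $s_{x_2}$ and $s_{x_4}$. Say that the one to $s_{x_i}$ meets the one to $s_{x_j}$, with $i$ odd and $j$ even. Exchanging their tails at a common vertex gives $f(x_j)\le f(x_i)$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:mono}
Suppose that $f$ does not alternate, and consider pairwise disjoint intervals of sites. Then $f$ is monotone on all but at most two of them. For every $c$, at most two of them contain both a value of $f$ above $c$ and a value below $c$.
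\end{lemma}
\begin{proof}
If the second claim fails, then $f-c$ changes sign three times, and $f$ alternates. If the first fails, then the increments of $f$ change sign three times. After possibly negating $f$, there are then sites $x_0<\dots<x_4$ with $f(x_0)<f(x_1)>f(x_2)<f(x_3)>f(x_4)$. Now $f$ alternates on the first four if $f(x_1)\le f(x_3)$, and on the last four otherwise.
\end{proof}

\section{Labels for Two Fans}\label{sec:fans}

This section proves the following statement about functions.

\begin{lemma}\label{lem:fans}
Let $\A$ and $\B$ be fans on $D$ sites with at most $N$ members each. Every member $f$ can be given a list $L(f)$ of $O(\sqrt D\log^4(2D)\log(2N))$ entries such that, for all $a\in\A$ and $b\in\B$,
\[
\min(a+b)\le\delta(L(a),L(b))<\min(a+b)+1.
\]
If all members are integer-valued, then the offsets are integers.
\end{lemma}

By repeating the last value of each function we may assume that $D=2^\Lambda$ with $\Lambda\ge1$. Nodes are those of the dyadic tree on the sites. The \emph{test sites} of a node are the leftmost sites of its blocks. We first study a single fan $\B$ with exactly $N$ members, and put $\tau=N/\sqrt D$.

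\paragraph{Buckets.} For a node $I=[l,r]$, partition $\B$ into the \emph{buckets} of $I$ according to the value of $\lfloor b(r)-b(l)\rfloor$. There are fewer than $2|I|$ buckets, so the nodes of any one depth have fewer than $2D$ buckets in total. In each bucket $E$ choose a member $g_E$ that minimizes the number of $b\in E$ for which $b-g_E$ is not monotone on $I$. For a test site $z$ of $I$, we say that $w$ \emph{supports} $b$ at $z$ if
\[
(w-b)(z)\ge\max_{x\in I}(w-b)(x).
\]
Let $b$ lie in the bucket $E$ of $I$. The node $I$ is \emph{good} for $b$ if it is a leaf, or if it is not the root and the following two conditions hold.
\begin{enumerate}[label=(G\arabic*),itemsep=0pt,topsep=2pt]
\item The function $b-g_E$ is monotone on $I$.
\item At each test site of $I$, at least $\tau$ members of $E$ support $b$.
\end{enumerate}
All other nodes are \emph{bad} for $b$. If $I$ is good for $b$, then any two values of $b-g_E$ on $I$ differ by less than $1$, by (G1) and the definition of buckets.

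\begin{lemma}\label{lem:good}
At least half of the members of $\B$ have $O(\Lambda^2\sqrt D)$ bad nodes.
\end{lemma}
\begin{proof}
Fix a depth, and let all sums range over the buckets $E$ of the nodes $I$ of that depth. Let $X_E$ count the ordered pairs in $E$ whose difference is not monotone on $I$. By Lemma~\ref{lem:mono}, $\sum X_E\le2N^2$. By the choice of $g_E$, at most $X_E/|E|\le\sqrt{X_E}$ members of $E$ violate (G1). By Cauchy--Schwarz, these violations number at most $\sqrt{2D\cdot2N^2}=2N\sqrt D$ in total.

For (G2), fix also the depth of a block of $I$, and let $z$ be the test site in that block. Let $X'_E$ count the ordered pairs $(b,w)$ in $E$ of which neither supports the other at $z$. For such a pair, $f=w-b$ satisfies $\min_If<f(z)<\max_If$. In particular $f$ is not monotone on the parent of the block, which contains both $I$ and $z$. By Lemma~\ref{lem:mono}, a given pair allows at most two such parents. Hence it allows at most four sites $z$, and at most two nodes $I$ for each $z$. Thus $\sum X'_E\le8N^2$.

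Let $Y_E$ be the set of members of $E$ with fewer than $\tau$ supporters at $z$. Counting the ordered pairs in $Y_E$ gives $|Y_E|^2\le2\tau|Y_E|+X'_E$, and so $|Y_E|\le2\tau+\sqrt{X'_E}$. Therefore
\[
\sum|Y_E|\le4\tau D+\sqrt{2D\cdot8N^2}=8N\sqrt D.
\]
Summing over the two depths, there are $O(\Lambda^2N\sqrt D)$ pairs of a member and a node that is bad for it. The lemma follows by Markov's inequality.
\end{proof}

Now let $a$ be any function on the sites. The \emph{contact} of $b\in\B$ is the leftmost site that minimizes $a+b$. A bucket of $I$ is \emph{active} for $a$ if it has a member for which $I$ is good and whose contact lies in $I$. The following bound is the key to the scheme.

\begin{lemma}\label{lem:active}
For every function $a$ and every set $\mathcal I$ of nodes, the nodes of $\mathcal I$ have at most $\Lambda^2|\mathcal I|+\Lambda(\Lambda+1)\sqrt D$ active buckets in total.
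\end{lemma}
\begin{proof}
Add to $a(x)$ a tiny positive multiple of $x$. This keeps all contacts, and makes the values of each $a+b$ distinct. A leaf has only one bucket, and the root has no active one. So consider another node $I=[l,r]$ that has an active bucket. Order the sites outside $I$ cyclically, starting from $r+1$, and denote this order by $\prec$. For $w\in\B$ put $\hat w=w-\min_I(a+w)$. On $I$ we have $\hat w\ge-a$, with equality at one site. Hence
\begin{equation}\label{eq:zero}
\text{every difference $\hat w'-\hat w$ takes a value $\ge0$ and a value $\le0$ on $I$.}
\end{equation}
Let $U$ be the pointwise minimum of the functions $\hat b$ over all $b\in\B$ with contact in $I$. Then $U\ge-a$ on all sites. Define
\[
V(w)=\{z\notin I:\hat w(z)<U(z)\}.
\]
Note that $V(w)$ contains every site $z$ with $(a+w)(z)<\min_I(a+w)$. We make two observations.

\emph{First, $V(w)$ is an interval of $\prec$.} It is an intersection of sets $\{z\notin I:f(z)<0\}$ with $f=\hat w-\hat b$. If one of these were not an interval, there would be sites $z_1\prec z_2\prec z_3$ with $f(z_1),f(z_3)<0\le f(z_2)$. Together with a site of $I$ where $f\ge0$, they would make $f$ alternate.

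\emph{Second, if $w(r)-w(l)<w'(r)-w'(l)$, then $f=\hat w'-\hat w$ has no sites $z\prec z'$ with $f(z)<0<f(z')$.} Suppose that it does, and recall that $f(l)<f(r)$. If $f(l)\le0\le f(r)$, then $f$ alternates on $l,r,z,z'$. If $f(r)<0$, then \eqref{eq:zero} gives a site $x$ with $l<x<r$ and $f(x)\ge0$, and $f$ alternates on $l,x,r,z'$. If $f(l)>0$, it gives such a site with $f(x)\le0$, and $f$ alternates on $l,x,r,z$.

For a bucket $E$ and a test site $z$, let $E(z)=\{w\in E:z\in V(w)\}$. Fix two test sites $z\prec z'$. We claim that for at most one bucket $E$, neither of $E(z)$ and $E(z')$ contains the other. Suppose that this holds for $E$ and $E'$, where $E'$ has the larger value of $\lfloor b(r)-b(l)\rfloor$. Take $w\in E(z')\setminus E(z)$ and $w'\in E'(z)\setminus E'(z')$. Then
\[
\hat w'(z)<U(z)\le\hat w(z)\qquad\text{and}\qquad\hat w(z')<U(z')\le\hat w'(z'),
\]
contrary to the second observation. So for all but at most $\Lambda^2$ buckets $E$ of $I$, the sets $E(z)$ form a chain. Call these buckets \emph{regular}.

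Call $w$ a \emph{witness} for $I$ if $V(w)$ is contained in one block of $I$. We claim that a regular active bucket $E$ contains at least $\tau$ witnesses. Let $b\in E$ make it active, and let $z$ be a test site with $E(z)$ largest. If $w\in E$ supports $b$ at $z$, then \eqref{eq:zero} gives $\hat w(z)\ge\hat b(z)\ge U(z)$. Thus $w\notin E(z)$, and so $V(w)$ contains no test site at all. An interval of $\prec$ that meets two blocks contains the test site of the later one. Hence $w$ is a witness, and the claim follows from (G2).

Finally, each $w$ is a witness for at most $\Lambda(\Lambda+1)$ nodes. Let $x$ be its contact, and suppose that $w$ is a witness for $I$ and $x\notin I$. Then $x\in V(w)$, so $V(w)$ lies in the block of $I$ that contains $x$. The sibling $J$ of that block contains $I$, misses $V(w)$, and is a block of the leaf $\{x\}$. It follows that the minimizer of $a+w$ on $J$ lies in $I$. So in all cases $I$ contains one of $\Lambda+1$ sites that depend only on $w$ and $a$, namely $x$ and the minimizers on the blocks of $\{x\}$. Each site lies in $\Lambda$ nodes other than the root.

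In total there are thus at most $\Lambda(\Lambda+1)N/\tau=\Lambda(\Lambda+1)\sqrt D$ regular active buckets.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:fans}]
We process $\B$ in $O(\log 2N)$ rounds. In each round we define buckets and good nodes for the fan of remaining members, and then \emph{retire} the members provided by Lemma~\ref{lem:good}. For a member $b$, with goodness as in its last round, let $\T(b)$ be the set of nodes all of whose proper ancestors are bad for $b$. Then $|\T(b)|=O(\Lambda^2\sqrt D)$. The good nodes in $\T(b)$ partition the sites, and we call them the \emph{pieces} of $b$. We do the same for $\A$.

Every bucket $E$ of every node $I$, in every round of $\B$, is a key. Put $g=g_E-\min_Ig_E$. This key is stored
\begin{itemize}[itemsep=0pt,topsep=2pt]
\item by $b\in E$, with offset $\max_I(b-g)$, if $b$ retires in this round and $I$ is a piece of $b$;
\item by $a\in\A$, with offset $\min_I(a+g)$, if $I\in\T(a)$ and $E$ is active for $a$.
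\end{itemize}
The buckets of $\A$ are further keys, stored by the same rules with the two fans exchanged. All offsets are nonnegative, and they are integers if the functions are. By Lemma~\ref{lem:active}, each round adds $O(\Lambda^4\sqrt D)$ entries to a list.

The two offsets of a common key sum to at least $\min_I(a+b)$, which proves the lower bound. For the upper bound, let $x$ be the leftmost minimizer of $a+b$. The pieces of $a$ and of $b$ that contain $x$ are nested. By symmetry, assume that the piece $I$ of $b$ contains the piece of $a$. Then $I\in\T(a)$, and the bucket of $b$ at $I$, in the round where $b$ retires, is active for $a$. So both lists contain this key, and
\[
\min_I(a+g)+\max_I(b-g)<a(x)+g(x)+b(x)-g(x)+1=\min(a+b)+1.\qedhere
\]
\end{proof}

\section{Vortices}\label{sec:vortex}

In this section $G$ is an $n$-vertex vortex disc of width $k$, with plane part $G_0$, layers $B_1,\dots,B_m$ and ports $p_1,\dots,p_m$. The boundary arc between $p_m$ and $p_1$ carries distinct vertices $s_0,\dots,s_{D-1}$ of $G_0$, in this order or its reverse. They are not ports, and they satisfy $d_{G_0}(s_x,s_{x+1})\le1$. We call these vertices sites as well.

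\begin{lemma}\label{lem:vortex}
There are $O(k^2\log^3n)$ fans, each member of which has an \emph{owner} in $V(G)$, such that every vertex owns $O(\log n)$ members of each fan, and for all $u$ and $x$,
\[
d_G(u,s_x)=\min\{b(x):b\text{ is owned by }u\}.
\]
If the lengths are integers, then the members are integer-valued.
\end{lemma}

By appending isolated ports we may assume that $m$ is a power of two. Nodes now refer to the dyadic tree on the positions $1,\dots,m$.

\paragraph{Hops.} A \emph{hop} is a geodesic of $G$ that lies in $G_0$, joins two ports $p_l$ and $p_r$ with $l<r$, and contains no other port. Its \emph{span} is $[l,r]$, and its \emph{end layers} are $B_l$ and $B_r$. Between two consecutive vortex vertices, a geodesic is either a hop or a single edge of the vortex.

A hop $\eta$ and the boundary arc through $p_l,\dots,p_r$ form a simple closed curve, whose interior is the \emph{shadow} of $\eta$. A vertex is \emph{under} $\eta$ if it lies in the shadow or has a position $t$ with $l<t<r$. No site and no vertex of $\eta$ is under $\eta$. If an edge has exactly one end under $\eta$, then its other end lies on $\eta$ or in an end layer.

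\begin{lemma}\label{lem:shield}
(a) A geodesic that has a vertex under a hop $\eta$, but no end under $\eta$, meets an end layer of $\eta$. (b) If some vertex is under two hops, then their spans intersect.
\end{lemma}
\begin{proof}
(a) Otherwise the geodesic meets $\eta$ both before and after that vertex. It then follows $\eta$ in between, which is impossible.

(b) Let $\eta$ and $\eta'$ have disjoint spans. The claim is clear for vortex vertices, so we show that the shadows are disjoint. By~(a), no vertex of $\eta'$ is under $\eta$. An edge of $\eta'$ through the shadow of $\eta$ would thus have both ends on $\eta$, and would belong to $\eta$. So the shadow of $\eta$ misses the curve that bounds the shadow of $\eta'$. It is connected, and its points near its boundary arc lie outside that curve. Hence all its points do.
\end{proof}

Suppose that the spans of a set of hops all contain the same two consecutive positions, and let $\eta^*$ be a \emph{widest} one, that is, one with a longest span. Then
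\begin{equation}\label{eq:wide}
\text{every hop of the set has the same ends as $\eta^*$, or has an end under $\eta^*$.}
\end{equation}

\begin{lemma}\label{lem:two}
For every node $J$ there is a set $\Pi_J$ of at most $14$ positions, including both ends of $J$, with the following property. Let a geodesic $Q$ that ends at a site use a hop $\eta$ from a position outside $J$ to one in $J$, and later a hop $\eta'$ from a position in $J$ to one outside. Then some vertex of $Q$ after the first vertex of $\eta$ has its position in $\Pi_J$.
\end{lemma}
\begin{proof}
We choose six positions for the case that $\eta'$ ends to the right of $J$; the other side is symmetric. Let $\mathcal H$ be the set of hops with one end in $J$ and the other to the right of $J$, and let $\eta^*$ be a widest one. Call a hop of $\mathcal H$ \emph{sealed} if some geodesic contains both it and another hop whose span contains its span. Let $\eta_1$ be a widest sealed hop, and let $\eta_2$ be the other hop in this definition. Put the positions of the ends of $\eta^*$, $\eta_1$ and $\eta_2$ into $\Pi_J$, as far as these hops exist.

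Suppose that $\eta$ starts to the left of $J$. The suffix of $Q$ that starts with $\eta$ has no end under $\eta^*$, and it contains $\eta'\in\mathcal H$. By~\eqref{eq:wide} and Lemma~\ref{lem:shield}(a), it meets an end layer of $\eta^*$. It cannot do so at its first vertex, which lies to the left of $J$.

Otherwise both $\eta$ and $\eta'$ belong to $\mathcal H$. They share at most an end, so their ends do not interleave and their spans are nested. The inner one is therefore sealed. If it has the same ends as $\eta_1$, then its last vertex is as required. If not, then by~\eqref{eq:wide} it has an end $p$ under $\eta_1$, and $p$ is also under $\eta_2$. Suppose that the suffix of $Q$ from $p$ avoids the end layers of $\eta_1$ and $\eta_2$. As it ends at a site, it contains an inner vertex of $\eta_1$ and an inner vertex of $\eta_2$. It then contains the geodesic between these two vertices, which passes through an end of $\eta_1$. This is a contradiction. So the suffix meets one of the four end layers, at a vertex other than $p$.
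\end{proof}

\paragraph{Runs.} For each node $J$ we define a set $Z_J$ of at most $3k$ vertices with positions in $J$. For a leaf $\{t\}$, let $Z_J=B_t$. For an inner node, let $t$ be the last position of its first half, and let $\eta_J$ be a widest hop with one end in each half. Then $Z_J$ consists of $B_t$ and, if $\eta_J$ exists, its two end layers.

Fix a vertex $u$. By Lemma~\ref{lem:shield}(b), the spans of the hops that have $u$ under them share a position $t_u$, which is arbitrary if there are no such hops. The \emph{zones} of $u$ are the leaf $\{t_u\}$ and its blocks. They partition the positions.

Let $Q$ be the geodesic from $u$ to a site. List its vortex vertices in order, and split the list into maximal groups of consecutive members whose positions lie in the same zone. The subpath of $Q$ from the first to the last member of a group is a \emph{run}. For a run $R$, let $J(R)$ be the smallest node that contains the positions of all its vortex vertices. It is contained in the zone of $R$.

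\begin{lemma}\label{lem:run}
Every run $R$ contains a vertex of $Z_{J(R)}$.
\end{lemma}
\begin{proof}
This is clear if $J=J(R)$ is a leaf. Otherwise $t_u\notin J$, and $R$ passes from one half of $J$ to the other. If it does so by an edge of the vortex, then it meets the layer $B_t\subseteq Z_J$. So assume that it does so by a hop, which means that $\eta_J$ exists. Extend $R$ backwards to the previous vortex vertex of $Q$, or to $u$ if there is none. Extend it forwards to the next vortex vertex, or to the site. Neither end of the extended path is under $\eta_J$: the neighboring vortex vertices lie in other zones, and $u$ is not under $\eta_J$ because $t_u\notin J$. By~\eqref{eq:wide} and Lemma~\ref{lem:shield}(a), the extended path meets an end layer of $\eta_J$. Its only vertices with positions in $J$ are those of $R$.
\end{proof}

Let $\Pi(u)$ be the union of the sets $\Pi_J$ over the zones $J$ of $u$, together with the position of $u$ if $u$ is a vortex vertex. Then $|\Pi(u)|=O(\log n)$. A run is \emph{known} if it has a vertex with position in $\Pi(u)$.

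\paragraph{Networks.} Write $Z_J=\{z_{J,1},\dots,z_{J,3k}\}$, with repetitions. A \emph{type} is a pair $(\ell,i)$ of a depth $\ell$ and an index $1\le i\le3k$. By Lemma~\ref{lem:run}, every run $R$ has a type $(\ell,i)$, in the sense that $J(R)$ has depth $\ell$ and $z_{J(R),i}\in R$.

A \emph{sheet} is a copy of $G_0$. Let $K$ be a node of depth at most $\ell$. To \emph{link} two sheets along $K$ with type $(\ell,i)$, we add one \emph{connector} for each node $J\subseteq K$ of depth $\ell$. The connector is a new copy of $z_{J,i}$. For every $t\in J$ it is joined to $p_t$ in both sheets, by edges of length $d_G(z_{J,i},p_t)$ if this is finite. Mirror one of the sheets, and let the two face each other along the arcs that carry the ports of $K$. The connectors then fit between them without crossings, since their nodes $J$ are disjoint intervals. The result is drawn in a disc whose boundary contains the rest of both boundaries.

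We use three kinds of \emph{networks}. Each has an \emph{output} sheet, whose sites are the sites of the network.
\begin{enumerate}[label=(N\arabic*),start=0,itemsep=1pt,topsep=2pt]
\item A single sheet, which is both the input and the output sheet.
\item For each type, an input sheet linked with that type to an output sheet, along the root.
\item For each depth $j$, each choice of left or right, and each two types of depth greater than $j$, the following network. It has one output sheet. For every node $K$ of depth $j$, let $K''$ be its half on the chosen side and $K'$ the other half. Add a middle sheet, linked to the output sheet along $K''$ with the second type. Add an input sheet, linked to this middle sheet along $K'$ with the first type.
\end{enumerate}
There are $O(k^2\log^3n)$ networks. Each link attaches a new sheet along an arc that was not used before. So each network is drawn in a disc, with its sites on the boundary in order. Mapping every copy to its original in $G$ does not increase distances.

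\begin{proof}[Proof of Lemma~\ref{lem:vortex}]
In each network $H$ we give a vertex $u$ the following \emph{sources}.
\begin{itemize}[itemsep=0pt,topsep=2pt]
\item If $u\in V(G_0)$, its copy in the input sheet. In (N2), we take the input sheet of the node $K$ that contains $t_u$.
\item Every connector whose node $J$ meets $\Pi(u)$.
\end{itemize}
These are $O(\log n)$ sources. Let $y$ be a source that is connected to the sites, and let $y_0$ be its original in $G$. If $d_G(u,y_0)$ is finite, then $u$ owns the function $x\mapsto d_G(u,y_0)+d_H(y,s_x)$. By Lemma~\ref{lem:monge}, the functions of one network form a fan. Each function owned by $u$ is at least $d_G(u,s_x)$ at $x$. It remains to find one that attains the length of the geodesic $Q$ from $u$ to $s_x$.

Let $R_1,\dots,R_q$ be the runs of $Q$. If $q=0$, then (N0) works. Otherwise, a run that is entered and left through $G_0$ starts and ends at ports of $J(R)$, so it can be replaced by two edges through its connector without changing the length. If a run is known, then its connector is a source of $u$, and it replaces the whole prefix of $Q$ up to that vertex. We also note two facts. If $R_1$ is not known, then $u$ is not a vortex vertex, and $Q$ reaches $R_1$ through $G_0$. If two consecutive runs are joined by an edge of the vortex, then both are known, because this edge joins end positions of their zones.

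If $R_q$ is known or $q=1$, then the network (N1) with the type of $R_q$ works. The source is the connector of $R_q$ in the first case, and the copy of $u$ otherwise.

So assume that $q\ge2$ and that $R_q$ is not known. Then $R_{q-1}$ and $R_q$ are joined by a hop. The lowest common ancestor $K$ of their zones contains $t_u$, and the two zones lie in different halves of $K$. Take the network (N2) with the depth of $K$, the side of $R_q$, and the types of $R_{q-1}$ and $R_q$. The hop is traced in the middle sheet of $K$. If $R_{q-1}$ is known, then its connector is a suitable source. If it is not known and $q=2$, then the copy of $u$ is.

The only remaining case is that $q\ge3$ and neither of the last two runs is known. Then $Q$ enters and leaves the zone $J$ of $R_{q-1}$ by hops. By Lemma~\ref{lem:two}, a vertex of $R_{q-1}$ or $R_q$ has its position in $\Pi_J\subseteq\Pi(u)$, a contradiction.
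\end{proof}

\section{The Labeling Scheme}\label{sec:scheme}

\begin{lemma}\label{lem:table}
Fix a proper minor-closed class. For every $\Delta\ge1$, every $n$-vertex graph of the class with nonnegative edge lengths has a $\Delta$-table of size $\tO(\sqrt\Delta)$.
\end{lemma}

We build such tables first for vortex discs, then for almost-embeddable graphs, and then for the whole class. The parameter $k$ is now a constant.

The first two steps use the following forest. Suppose that $G$ consists of a connected graph $G_0$ and layered vortices, with at least one port. For each $y\in V(G_0)$, take the geodesic to $y$ from the nearest port, with respect to the perturbed lengths. It has no other vortex vertex, so it lies in $G_0$. These geodesics form the \emph{port forest} $F$, a spanning forest of $G_0$ rooted at the ports. Let $\lambda(y)$ be the length of the root path of $y$, and let $\lambda=0$ on the vortices. Along an edge, $\lambda$ changes by at most the length of that edge.

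\paragraph{Vortex discs.} Let $G$ be a vortex disc. By adding a port and long edges, we may assume that $m\ge1$, and that $G_0$ is connected and contains all edges $p_tp_{t+1}$. The \emph{image} of a vertex is $p_t$ if the vertex lies in $B_t$, and is the vertex itself otherwise. The image of a path of $G$ is connected in $G_0$. For $i\ge0$, define the \emph{strip}
\[
S_i=\{y\in V(G_0):i\Delta\le\lambda(y)<(i+2)\Delta\}.
\]
Each vertex of $G_0$ lies in at most two strips, and the image of any path of length at most $\Delta$ lies in one strip.

We decompose each strip $S_i$ as in~\cite{Tho04}. Add a vertex $\rho$ outside the disc, adjacent to all ports. Then $G_0+\rho$ is planar, and $F+\rho$ is a spanning tree of it. We maintain a set $K$ that is closed under taking ancestors in this tree, starting with $K=\{\rho\}\cup\{y\in V(G_0):\lambda(y)<i\Delta\}$. While $G_0[S_i\setminus K]$ has a component $C$, we do the following. The parent of each vertex of $C$ lies in $C\cup K$. So we may contract $K$ to a root of weight $0$, and apply Proposition~\ref{prop:sep} to this root and $C$, with unit weights on $C$. This gives at most three paths of $F$ within $C$, each part of a root path and of length less than $2\Delta$. We \emph{assign} them to all vertices of $G$ whose image is in $C$, and we add them to $K$.

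Components halve in size, so each vertex is assigned $O(\log n)$ paths. Let $Q$ be a geodesic of length at most $\Delta$, and take a strip that contains its image. When this image first meets $K$, it was still contained in one component. Hence some path $P$ is assigned to both ends of $Q$ and meets the image of $Q$. It thus suffices to give, for each $P$, lists of size $\tO(\sqrt\Delta)$ that cover all such pairs.

Let $P^+$ be the root path of $F$ that ends with $P$, and let $p_r$ be its root. We make the vertices of $B_r$ hubs for the vertices to which $P$ is assigned. It remains to treat geodesics $Q$ that avoid $B_r$ and contain a vertex $y$ of $P$; in particular, $P^+$ has an edge. For each integer $0\le x\le|P|$, where $|P|$ is the length of $P$, let $s_x$ be a point of $P$ at distance $x$ from its first vertex. We subdivide edges to make these $D\le2\Delta+1$ points vertices.

Now delete $B_r\setminus\{p_r\}$ and the vortex edges at $p_r$, and slit the disc along $P^+$, starting from the boundary. This replaces $P^+$ by two copies that share their last vertex. The result $G'$ is a vortex disc with ports $p_{r+1},\dots,p_m,p_1,\dots,p_{r-1}$, and both copies of $P^+$ lie on its boundary arc between $p_{r-1}$ and $p_{r+1}$. Apply Lemma~\ref{lem:vortex} to $G'$ twice, with the sites $s_x$ of either copy. Then apply Lemma~\ref{lem:fans} to every ordered pair $(\A,\B)$ of the resulting fans. If $P$ is assigned to $u$, then $L^+(u)$ receives the lists of the members of $\A$ owned by copies of $u$, and $L^-(u)$ receives those of the members of $\B$ owned by copies of $u$. These are $\tO(\sqrt\Delta)$ entries in total.

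The lists are sound, since $a(x)+b(x)\ge d_G(u,s_x)+d_G(v,s_x)$ whenever $a$ and $b$ are owned by copies of $u$ and $v$. To see that they cover the ends $u,v$ of $Q$, recall that $Q$ meets the geodesic $P^+$ in a single subpath. So each of the two parts of $Q$, from $u$ to $y$ and from $v$ to $y$, lifts to a path of $G'$ that ends at a copy of $y$. Some $s_x$ is at distance less than $1$ from $y$ along $P$, and at distance $0$ if the lengths are integers. By Lemma~\ref{lem:vortex}, there are members $a$ and $b$, owned by copies of $u$ and $v$, with $a(x)+b(x)<d_G(u,v)+2$. In the integer case, $a(x)+b(x)=d_G(u,v)$. Lemma~\ref{lem:fans} adds an error of less than $1$, which is $0$ in the integer case.

\paragraph{Surfaces.} Let $G$ be $k$-almost-embeddable on a surface $\Sigma$. We make the apex vertices hubs for all vertices and delete them, and we make the vortices layered. By adding a hole and ports if necessary, we may assume that $\Sigma$ has a boundary and that every boundary circle has a port. By adding long edges, we may assume that $G_0$ is connected, contains the boundary circles, and has only discs as faces.

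We use the forest--cotree decomposition~\cite{Epp03,EN11}. Choose a spanning tree of the dual graph that crosses neither $F$ nor the boundary. By Euler's formula, $1-\chi(\Sigma)=O(1)$ edges are neither crossed by this tree, nor in $F$, nor on the boundary. Cutting $\Sigma$ along them and $F$ gives a disc. The same holds if we cut only along the graph $\Gamma$ formed by these edges and the root paths of their ends, since the rest of $F$ can be glued back leaf by leaf.

Let $Y$ consist of the ends of these $O(1)$ edges, the vertices of degree at least $3$ in $\Gamma$, and the layers of the ports in $\Gamma$. Then $|Y|=O(1)$, and we make $Y$ hubs for all vertices. The graph $\Gamma-Y$ consists of $O(1)$ paths, which we call \emph{seams}. Each seam is part of a root path, and hence is a geodesic.

Delete $Y$ and cut along $\Gamma$. We obtain a graph $G'$ whose plane part is drawn in a disc. The boundary of this disc carries two copies of each seam, and the remaining stretches of the vortices, on disjoint arcs. Consider any sequence of distinct seams, with one of the two copies chosen for each. It defines a \emph{chain} of copies of $G'$, in which the $i$th is glued, along the chosen copy of the $i$th seam, to the other copy of that seam in the next. Discs glued in a chain along disjoint boundary arcs form a disc. The stretches along its boundary concatenate into one layered vortex of width $k$. So we obtain $O(1)$ vortex discs with $O(n)$ vertices each, and each of them maps to $G$ without increasing distances.

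A geodesic of $G$ that avoids $Y$ meets each seam in at most one subpath. It therefore passes between the two sides of a seam at most once, and it lifts to one of the chains. We build a $\Delta$-table for each chain, and let every vertex of $G$ inherit from its $O(1)$ copies. Together with the hubs, this is a $\Delta$-table of $G$ of size $\tO(\sqrt\Delta)$.

\paragraph{Tree-decompositions.} Let $G$ belong to the class. We may assume that $G$ is connected, since components can use disjoint keys. Take the decomposition of Proposition~\ref{prop:gm}, with tree $T$ and bags $X_\nu$. Give each edge $yy'$ of each torso the length $d_G(y,y')$. Distances in a torso then equal those in $G$, and we build a $\Delta$-table for every torso.

For each vertex $u$, fix a node $\nu(u)$ of $T$ whose bag contains $u$. Take a centroid decomposition of $T$, and let $\nu$ be one of the $O(\log n)$ ancestors of $\nu(u)$ in it, including $\nu(u)$ itself. Put $A(u,\nu)=\{u\}$ if $\nu=\nu(u)$. Otherwise, let $A(u,\nu)$ be the adhesion set of the edge of $T$ that leaves $\nu$ towards $\nu(u)$. The vertex $u$ inherits, from the table of the torso of $X_\nu$, the lists of all vertices of $A(u,\nu)$.

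For vertices $u$ and $v$, the lowest common centroid ancestor $\nu$ of $\nu(u)$ and $\nu(v)$ lies on the path of $T$ between them. So the geodesic from $u$ to $v$ meets $X_\nu$. Its first vertex in $X_\nu$ lies in $A(u,\nu)$, and its last lies in $A(v,\nu)$. If $d_G(u,v)\le\Delta$, then the table of the torso covers these two vertices, and so the inherited lists cover $(u,v)$. This proves Lemma~\ref{lem:table}.\qed

\paragraph{Labels and decoding.} We now prove Theorem~\ref{thm:weighted}. Given a $\Delta$-table, we discard the entries with offset at least $\Delta+3$, round the other offsets up to integers, and number the keys. An entry then takes $O(\log(n\Delta))$ bits. The label of $u$ consists of $L^+(u)$, $L^-(u)$ and an identifier of $u$, and the decoder computes $\delta(u,v)$. For integer lengths nothing is rounded, and Lemma~\ref{lem:table} gives part~(a).

For part~(b), let $\Delta=(nW)^{2/3}$. Every geodesic longer than $\Delta$ has more than $\Delta/W$ vertices, and there are at most $n^2$ geodesics. The greedy algorithm therefore finds $O((nW/\Delta)\log n)$ vertices that meet all such geodesics. We add them to the labels of part~(a) as hubs for all vertices. The decoder is now exact for all pairs, and the size is
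\[
\big(\sqrt\Delta+nW/\Delta\big)(\log n)^{O(1)}=(nW)^{1/3}(\log n)^{O(1)}.
\]
With $W=1$ this proves Theorem~\ref{thm:main}.

For part~(c), we may assume that $1/\varepsilon$ is an integer. For each $0\le j\le\lceil\log(nW)\rceil$, multiply all lengths by $10/(\varepsilon2^j)$ and build labels for $\Delta=10/\varepsilon$. The decoder outputs $0$ if $u=v$. Otherwise it scales the estimates back and outputs the smallest. No estimate is below $d=d_G(u,v)$. For the $j$ with $2^{j-1}<d\le2^j$, the error after rounding is less than $5$ scaled units, that is, less than $\varepsilon2^{j-1}<\varepsilon d$.\qed

\paragraph{Running time.} Given the decomposition and the embeddings of Proposition~\ref{prop:gm}, the tables can be built in time polynomial in $n$ and $\Delta$. If the lists are sorted by key, then the decoder merges them in time linear in their length.

\appendix
\section{Lower Bounds}\label{app:lower}

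Both constructions follow the method of Gavoille et al.~\cite{GPPR04}, and we include them for completeness. Each encodes an arbitrary matrix $\xi\in\{0,1\}^{q\times q}$ in the distances between $2q$ vertices, so that one of their labels has $\Omega(q)$ bits.

\paragraph{Planar graphs.} Take the grid with vertices $(r,c)$, $0\le r,c\le q$. Edges within row $r$ have length $h_r=2(q-r)+2$, and edges between rows have length $2q$. For $r,c\ge1$, add a diagonal from $(r,c-1)$ to $(r-1,c)$ of length $h_r+2q-\xi_{rc}$. We claim that for $i,j\ge1$,
\[
d\big((i,0),(0,j)\big)=2qi+jh_i-\xi_{ij}.
\]
This length is attained by following row $i$, the diagonal with index $(i,j)$, and column $j$.

For any other path, charge $2q$ to each change of row and the rest of the length to the changes of column. If there are $i+2s$ changes of row, then the path stays in rows at most $i+s$, so each change of column costs at least $h_i-2s-1$. For $s\ge1$, the length is thus at least $2qi+jh_i+4qs-q(2s+1)>2qi+jh_i$. For $s=0$, each change of column costs at least $h_i$, except for at most one diagonal that leaves row $i$ and may save $1$. Those in rows $r<i$ cost at least $h_i+1$. So the length is below $2qi+jh_i$ only if there are exactly $j$ changes of column, all starting in row $i$, and the last is a diagonal with $\xi_{ij}=1$. This proves the claim.

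The graph has $O(q^2)$ vertices and integer lengths $O(q)$, and the distances above are at most $4q^2$. Taking $q=\Theta(\sqrt\Delta)$ gives the bound $\Omega(\sqrt\Delta)$ in Theorem~\ref{thm:weighted}(a), for $\Delta\le n$. Subdividing the edges into parts of length at most $W$ gives $O(q^2\lceil q/W\rceil)$ vertices, and so the bound $\Omega((nW)^{1/3})$ in~(b). Finally, a $(1+\varepsilon)$-approximation determines these distances if $\varepsilon<1/(4q^2)$. This gives the bound $\Omega(\varepsilon^{-1/2})$ in~(c), for $\varepsilon\ge1/n$ and $W=\sqrt n$.

\paragraph{Products.} Take vertices $(r,c,e)$ with $0\le r,c\le q$ and $e\in\{0,1\}$. Join $(r,c-1,0)$ to $(r,c,0)$, and join $(r-1,c,1)$ to $(r,c,1)$. Join $(r,c,0)$ to $(r,c,1)$ if $r,c\ge1$ and $\xi_{rc}=1$. This is a subgraph of $H\boxtimes P$, where $P$ is a path and $H=P\boxtimes K_2$ has treewidth $3$. A path from $(i,0,0)$ to $(0,j,1)$ has at least $i+j$ edges of the first two kinds and at least one of the third. If it has exactly one of the third kind, then that edge is at $(i,j)$. So the distance equals $i+j+1$ if and only if $\xi_{ij}=1$, and labels of size $\Omega(q)=\Omega(\sqrt n)$ are needed.

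\end{document}
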